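\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newenvironment{proof}{{\bf Proof:}\newline}{\begin{flushright}$\Box$\end{flushright}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{{\cal T}}

\begin{document}
\title{Thurston's Algorithm and Circle Maps\\ of Real Critical Order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Circle homeomorphisms are considered which are composed of
linear-fractional maps and of powers with arbitrary real exponents
greater than $1$. We show that a periodic pattern of critical orbits is
realized by such a map exactly when it has no obstruction, a condition
that does not involve the exponents. The realization is then unique, and
Thurston's algorithm converges to it exponentially fast from every
initial position. The reason is that a single Riemannian metric on the
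space of ideal polygons is contracted by all real roots at once.

These results are then applied to a $k$-parameter family with $k$
critical points of arbitrary orders. Every periodic pattern occurs in it
exactly once.
\end{abstract}

\section{Introduction}
\subsection{Results and methods}
Thurston's algorithm looks for a map with a prescribed finite critical
orbit. One guesses the position of the orbit, takes the member of the
family which has the guessed critical values, pulls the guess back by
that map, and repeats. Two kinds of arguments have been used to study the
equations which the algorithm tries to solve.

\subparagraph{Holomorphic arguments.}
For rational maps the pull-back does not expand the Teichm\"uller metric.
This leads to Thurston's theorem on existence, uniqueness and
convergence, see \cite{MT}, \cite{DH} and, for real polynomials,
\cite{BMS}. Analytic circle maps of Arnold's type are treated by
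holomorphic methods in \cite{RvS}. A power with a non-integer exponent is
not a branched covering of the sphere, and so is outside this theory.
Levin, Shen and van Strien \cite{LSvS} developed a local substitute. For
$|x|^{\ell}+c$ it gives uniqueness and transversality when $\ell$ is
large compared with the number of visits of the critical orbit to the
decreasing branch. For critical circle maps, non-integer exponents close
to odd integers are reached by perturbation in \cite{GY}, where the
subject is renormalization.

\subparagraph{Real arguments.}
Smania \cite{Sm} has recently given a real proof of transversality and of
monotonicity of entropy for $|x|^{\ell}+c$ with any $\ell>1$; see also
Benedicks and Rodrigues \cite{BR}. These theorems concern one critical
point and one parameter, and they do not say that the algorithm
converges.

\paragraph{The problem.}
Bielefeld, Tangerman, Veerman and Milnor \cite{list} asked whether the
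algorithm converges for the unimodal family with a turning point of real
order. They also asked for properties of a family which guarantee
convergence. Behind both questions stands a general one: is there a
Thurston theorem when the critical orders are not integers?

We prove such a theorem for circle homeomorphisms, in the class generated
by linear-fractional maps and powers. It covers any number of critical
points, all real exponents greater than $1$, and all periodic patterns.
To our knowledge no theorem of this kind was available for a non-integer
exponent. We do not settle the unimodal question of \cite{list}: the
proof uses that our maps preserve the cyclic order.

The argument has two independent parts. The Contraction Lemma of
Section~2 supplies the metric which replaces Teichm\"uller's. Section~3
decides when the iterates of the algorithm stay in a compact set. The Main
Theorem is stated in Section~4 and deduced from these two parts in
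Section~5. No outside results are needed.

\subsection{Polygons and their Poincar\'e coordinates}
We identify the circle with $\R\cup\{\infty\}$, on which
$G=PSL(2,\R)$ acts. A {\bf polygon} is a list of $n\geq4$ distinct points
$x_i$, $i\in\Z/n$, in positive cyclic order. The space of polygons modulo
$G$ is denoted by $\T_n$. It is diffeomorphic to $\R^{n-3}$.

A {\bf chord} is a pair $e=\{a,b\}$ of distinct indices. Given a chord,
we move $x_a$ to $0$ and $x_b$ to $\infty$ and write the other points as
\begin{equation}\label{eq:coord}
x_i=\epsilon_i\exp t_i\;,\qquad \epsilon_i=\pm1\;.
\end{equation}
The signs depend only on the indices. The numbers $t_i$, taken up to a
common translation, are coordinates on $\T_n$. This is the Poincar\'e
model of an interval, as used by \'Swi\c{a}tek \cite{Sw}, applied to both
arcs between $x_a$ and $x_b$ at the same time.

For $\ell>1$ let $P_\ell(x)={\rm sgn}(x)|x|^{\ell}$, with
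$P_\ell(\infty)=\infty$. An {\bf $\ell$-factor} is a map
\[F=B\circ P_\ell\circ A\;,\qquad A,B\in G\;.\]
Its critical points are $A^{-1}(0)$ and $A^{-1}(\infty)$. The {\bf root
map} $R_{e,\ell}:\T_n\to\T_n$ is defined in the coordinates
(\ref{eq:coord}) by
\[t_i\mapsto t_i/\ell\;.\]
It is a real-analytic diffeomorphism. It does not depend on the order of
$a$ and $b$, because $P_\ell$ commutes with $\iota(x)=-1/x$.

\begin{lem}\label{lem:factor}
Let $x$ and $y$ be polygons and $e=\{a,b\}$. An $\ell$-factor with
critical points $x_a,x_b$ which sends each $x_i$ to $y_i$ exists if and
only if $x=R_{e,\ell}(y)$ in $\T_n$. It is then unique.
\end{lem}
\begin{proof}
The stabilizer of $\{0,\infty\}$ in $G$ is generated by $\iota$ and the
dilations, and $P_\ell$ normalizes it. Hence two $\ell$-factors with the
same critical points differ by postcomposition with an element of $G$.
After the normalization $x_a=0$, $x_b=\infty$, the factors in question
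are therefore the maps $B\circ P_\ell$. This gives the first claim. The
images of three points determine $B$, which gives the second.
\end{proof}

\section{Contraction Lemma}
\subsection{The statement}
\paragraph{Contraction Lemma.}
\begin{em}
There is a smooth Riemannian metric on $\T_n$, invariant under cyclic
shifts of the indices, such that
\[\|DR_{e,\ell}(y)\|<1\]
for every chord $e$, every real $\ell>1$ and every $y\in\T_n$.
\end{em}

\subparagraph{A comment.}
The point is that the metric depends neither on $e$ nor on $\ell$. It is
dual to a quadratic form with kernel $(x-y)^2\log|x-y|$. This kernel is
the Green function of the Weil--Petersson metric on the group of circle
diffeomorphisms (see \cite{NV}), and the resulting metric on finitely
many points is known from the study of geodesics in that group \cite{Ku}.
The new fact is its behavior under roots. We derive all the properties we
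need directly.

\subsection{Proof of the Contraction Lemma}
\paragraph{The quadratic form.}
Represent each $x_i$ by a vector $p_i=(p_i^1,p_i^2)\in\R^2$ with
$x_i=p_i^1/p_i^2$. A motion of the polygon has velocities
$v_i=\det(\dot p_i,p_i)$. The motions induced by $G$ are those with
$v_i=q(p_i)$ for a quadratic form $q$ on $\R^2$. So a covector on $\T_n$
is a list of real numbers $m_i$, acting by $\sum m_iv_i$, such that
\begin{equation}\label{eq:moments}
\sum_i m_i\,q(p_i)=0\quad\mbox{for every quadratic form $q$.}
\end{equation}
Put $d_{ij}=\det(p_i,p_j)$ and
\[Q(m)=\sum_{i\neq j}m_im_j\,d_{ij}^2\log|d_{ij}|\;.\]

If $p_i$ is replaced by $\lambda_ip_i$, then $m_i$ becomes
$\lambda_i^{-2}m_i$, and $Q$ changes by
\[2\sum_i m_i\log|\lambda_i|\sum_j m_jd_{ij}^2\;.\]
The inner sum vanishes by (\ref{eq:moments}). The form is also unchanged
when an element of $SL(2,\R)$ is applied to all the $p_i$. Thus $Q$ is a
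well defined smooth quadratic form on the cotangent bundle of $\T_n$. It
is clearly invariant under shifts of the indices.

\paragraph{The form in Poincar\'e coordinates.}
Fix a chord $e=\{a,b\}$. In the coordinates (\ref{eq:coord}) a covector
is written as $\sum\mu_i\,dt_i$ with $\sum\mu_i=0$. Until the end of this
section, sums run over the indices other than $a$ and $b$.

\begin{lem}\label{lem:kernel}
We have $Q=\sum_{i,j}\mu_i\mu_jK_{\epsilon_i\epsilon_j}(t_i-t_j)$, where
for $\eta=\pm1$
\[K_\eta(t)=\eta\,\bigl[(\cosh t-\eta)\log(2\cosh t-2\eta)-t\sinh t\bigr]\;,\]
and $K_1(0)=0$.
\end{lem}
\begin{proof}
Take $p_a=(0,1)$, $p_b=(1,0)$ and
$p_i=(\epsilon_ie^{t_i/2},e^{-t_i/2})$. Then $v_i=\epsilon_i\dot t_i$, so
$\mu_i=\epsilon_im_i$. The conditions (\ref{eq:moments}) become
\[\sum\mu_i=0\;,\qquad m_a=-\sum m_je^{-t_j}\;,\qquad
m_b=-\sum m_je^{t_j}\;.\]
Since $d_{ij}^2=2\cosh(t_i-t_j)-2\epsilon_i\epsilon_j$, the pairs which
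avoid $a$ and $b$ produce the logarithmic term of $K$. The pair $\{a,b\}$
contributes nothing, as $|d_{ab}|=1$. The remaining pairs contribute
\begin{eqnarray*}
m_a\sum m_it_ie^{t_i}-m_b\sum m_it_ie^{-t_i}
&=&-2\sum_{i,j}m_im_j\,t_i\sinh(t_i-t_j)\\
&=&-\sum_{i,j}m_im_j(t_i-t_j)\sinh(t_i-t_j)\;.
\end{eqnarray*}
Finally, $m_im_j=\epsilon_i\epsilon_j\mu_i\mu_j$.
\end{proof}

\paragraph{Diagonalization.}
We introduce two exponential sums
\[U(\xi)=\sum_j\mu_je^{i\xi t_j}\;,\qquad
V(\xi)=\sum_j\epsilon_j\mu_je^{i\xi t_j}\]
and two weights
\[{\cal A}(\xi)=\frac{\xi^2}{1+\xi^2}\coth\frac{\pi\xi}{2}\;,\qquad
{\cal B}(\xi)=\frac{\xi^2}{1+\xi^2}\tanh\frac{\pi\xi}{2}\;.\]

\begin{lem}\label{lem:fourier}
\begin{equation}\label{eq:fourier}
Q=\int_0^\infty\bigl({\cal A}(\xi)|U(\xi)|^2+{\cal B}(\xi)|V(\xi)|^2\bigr)
\frac{d\xi}{\xi^3}\;.
\end{equation}
In particular, $Q$ is positive definite.
\end{lem}
\begin{proof}
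Differentiation gives
\[K_\eta''-K_\eta=1+\log(2\cosh t-2\eta)
=1+|t|+2\log(1-\eta e^{-|t|})\;.\]
This holds in the sense of distributions, because $K_\eta$ is $C^1$ and
its second derivative is locally integrable. The function
\[k_\eta(t):=K_\eta(t)+|t|+1
=\eta|t|e^{-|t|}+1+2(\eta\cosh t-1)\log(1-\eta e^{-|t|})\]
is continuous, decays exponentially, and satisfies
\[k_\eta''-k_\eta=2\delta_0-2\sum_{s=1}^\infty\frac{\eta^s}{s}e^{-s|t|}\;.\]
Its Fourier transform $\int k_\eta(t)e^{-i\xi t}dt$ is therefore
\[\hat k_\eta(\xi)=\frac{1}{1+\xi^2}
\Bigl(4\sum_{s=1}^\infty\frac{\eta^s}{s^2+\xi^2}-2\Bigr)\;,\]
which is integrable.

Now use $|t|=\frac1\pi\int_\R(1-\cos\xi t)\,\xi^{-2}d\xi$ and
$\sum\mu_i=0$. Lemma~\ref{lem:kernel} becomes
\[Q=\frac{1}{2\pi}\int_\R\sum_{i,j}\mu_i\mu_j\,
w_{\epsilon_i\epsilon_j}(\xi)\cos\xi(t_i-t_j)\,d\xi\;,\]
where
\[w_\eta(\xi)=\frac{2}{\xi^2}+\hat k_\eta(\xi)
=\frac{2}{1+\xi^2}\sum_{s\in\Z}\frac{\eta^s}{s^2+\xi^2}\;.\]
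The last series is $\pi\coth(\pi\xi)/\xi$ for $\eta=1$, and
$\pi/(\xi\sinh\pi\xi)$ for $\eta=-1$. Since
$\coth z\pm1/\sinh z$ equals $\coth(z/2)$ and $\tanh(z/2)$ respectively,
we get, for $\xi>0$,
\[w_\eta(\xi)=\pi\,\frac{{\cal A}(\xi)+\eta{\cal B}(\xi)}{\xi^3}\;.\]
The integrand is even in $\xi$, so this is (\ref{eq:fourier}). The
integral converges at $0$ because $U(0)=0$.

The numbers $t_j$ which belong to one arc are distinct. So, if
$\mu\neq0$, one of the sums $U\pm V$ is not identically zero. Hence
$Q>0$.
\end{proof}

\begin{lem}\label{lem:mono}
Both ${\cal A}$ and ${\cal B}$ are strictly increasing on $(0,\infty)$.
\end{lem}
\begin{proof}
${\cal B}$ is a product of positive increasing functions. For the other
weight,
\[\frac{{\cal A}'(\xi)}{{\cal A}(\xi)}
=\frac{2}{\xi(1+\xi^2)}-\frac{\pi}{\sinh\pi\xi}\;.\]
This is positive because
$2\sinh\pi\xi>2\pi\xi+\pi^3\xi^3/3>\pi\xi(1+\xi^2)$.
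\end{proof}

\paragraph{End of the proof.}
We give $\T_n$ the metric dual to $Q$. Let $x=R_{e,\ell}(y)$ have
coordinates $t_i$, so that $y$ has coordinates $\ell t_i$. A covector
$\mu\neq0$ at $x$ pulls back to the covector $\mu/\ell$ at $y$. The
exponential sums of the latter are $U(\ell\xi)/\ell$ and
$V(\ell\xi)/\ell$. After a change of variable in (\ref{eq:fourier}),
\[Q_y(R_{e,\ell}^*\mu)=\int_0^\infty
\bigl({\cal A}(\xi/\ell)|U(\xi)|^2+{\cal B}(\xi/\ell)|V(\xi)|^2\bigr)
\frac{d\xi}{\xi^3}\;.\]
By Lemma~\ref{lem:mono} this is strictly less than $Q_x(\mu)$. So the
adjoint of $DR_{e,\ell}(y)$ has norm less than $1$, and the same is true
of $DR_{e,\ell}(y)$.

\section{How polygons degenerate}
The contraction we have obtained is not uniform on $\T_n$. To use it we
must keep the polygons in a compact set, and for that we follow their
cross-ratios.

\paragraph{Cuts.}
The arc $(x_i,x_{i+1})$ is the {\bf $i$-th gap} of the polygon. A
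{\bf cut} is a pair $\kappa=\{i,j\}$ of distinct, non-adjacent gaps. It
divides $\Z/n$ into two blocks of consecutive indices, each with at least
two elements. A chord {\bf crosses} the cut if it has one end in each
block. Equivalently, the two gaps lie on different sides of the chord.

The {\bf size} of the cut is
\[L_\kappa(x)=\int_{x_i}^{x_{i+1}}\!\!\int_{x_j}^{x_{j+1}}
\frac{du\,dw}{(u-w)^2}\;,\]
where the integrals are taken over the gaps. This is the Liouville measure
of the product of the gaps (compare \cite{Bo}). It is the logarithm of a
cross-ratio, and so is a positive continuous function on $\T_n$. We write
$L(x)=\max_\kappa L_\kappa(x)$.

\begin{lem}\label{lem:compact}
For every $M$ the set $\{x\in\T_n:L(x)\leq M\}$ is compact.
\end{lem}
\begin{proof}
Normalize $x_0=\infty$, $x_1=0$, $x_2=1$, and let $2\leq i<j\leq n-1$.
Each of the sets
\[(-\infty,0)\times(x_i,x_j)\qquad\mbox{and}\qquad
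(0,x_i)\times(x_j,\infty)\]
is, up to measure zero, a union of fewer than $n^2$ products of
non-adjacent gaps. Their Liouville measures are $\log(x_j/x_i)$ and
$\log(x_j/(x_j-x_i))$. Both are thus at most $n^2M$. It follows that the
points $x_2,\ldots,x_{n-1}$ are bounded and that their mutual distances
are bounded away from zero.
\end{proof}

\paragraph{The effect of a root.}
\begin{lem}\label{lem:cuts}
Let $x=R_{e,\ell}(y)$ and let $\kappa$ be a cut.
\begin{itemize}
\item If $e$ does not cross $\kappa$, then
$L_\kappa(y)<L_\kappa(x)\leq L_\kappa(y)+\log\ell$.
\item If $e$ crosses $\kappa$, then
$L_\kappa(x)\leq L_\kappa(y)/\ell+\log16$.
\end{itemize}
\end{lem}
\begin{proof}
In the coordinate $t$ of (\ref{eq:coord}), the two gaps of $y$ become
intervals $I$ and $J$, possibly unbounded. The gaps of $x$ become $I/\ell$
and $J/\ell$.

Suppose first that the gaps are on the same side of $e$, with $I$ to the
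left of $J$. Put
\[h(u)=\frac{1}{4\sinh^2(u/2)}\;,\qquad
h_\ell(u)=\ell^{-2}h(u/\ell)\;.\]
Then $L_\kappa(y)$ and $L_\kappa(x)$ are the integrals over $I\times J$ of
$h(t-s)$ and $h_\ell(t-s)$ respectively. Since $u^2h(u)$ decreases
strictly on $(0,\infty)$, we have $h_\ell>h$. This is the lower estimate.
For each $u>0$ the set $\{s\in I:s+u\in J\}$ has length at most $u$.
Therefore
\[L_\kappa(x)-L_\kappa(y)\leq\int_0^\infty u\,(h_\ell(u)-h(u))\,du
=\lim_{\delta\to0}\int_{\delta/\ell}^{\delta}u\,h(u)\,du=\log\ell\;.\]

If the gaps are on different sides, then
\[L_\kappa(y)=\int_\R\frac{|I\cap(J+u)|}{4\cosh^2(u/2)}\,du\;.\]
The length $|I\cap J|$ is finite, because the gaps have no common
endpoint. The numerator is a $1$-Lipschitz function of $u$. The weight
$1/(4\cosh^2(u/2))$ is a probability density whose first absolute moment
is $\log4$. Hence $L_\kappa(y)$ differs from $|I\cap J|$ by at most
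$\log4$. In the same way, $L_\kappa(x)$ differs from $|I\cap J|/\ell$ by
at most $\log4$. The second claim follows.
\end{proof}

\section{Thurston's theorem for real exponents}
\subsection{The setting and the statements}
\paragraph{The maps.}
We fix real numbers $\ell_1,\ldots,\ell_k>1$. A {\bf chain} is a circle
homeomorphism given together with a decomposition
\[f=F_k\circ\cdots\circ F_1\;,\]
where $F_j$ is an $\ell_j$-factor. Two chains are {\bf equivalent} if
$\tilde F_j=M_j\circ F_j\circ M_{j-1}^{-1}$ for some $M_j\in G$ with
$M_k=M_0$.

\paragraph{Patterns.}
A {\bf pattern} consists of an integer $n\geq4$, a residue $r\in\Z/n$,
and chords $e_1,\ldots,e_k$. A chain {\bf realizes} the pattern on a
polygon $x$ if:
\begin{itemize}
\item $f(x_i)=x_{i+r}$ for all $i$;
\item the critical points of $F_j$ are the images of the points $x_a$,
$a\in e_j$, under $F_{j-1}\circ\cdots\circ F_1$.
\end{itemize}
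If all critical points of a chain are periodic, then any finite invariant
set which contains them and has at least four points carries a pattern.

\begin{defi}
An {\bf obstruction} for a pattern is a cut $\kappa$ such that none of
the shifted cuts $\kappa+sr$, $s\in\Z$, is crossed by any of the chords
$e_j$.
\end{defi}

For example, let $k=1$, $n=4$, $r=2$ and $e_1=\{0,1\}$. The cut with
blocks $\{0,1\}$ and $\{2,3\}$ is an obstruction.

\paragraph{The algorithm.}
Let $S:\T_n\to\T_n$ be the shift $(Sx)_i=x_{i+r}$. {\bf Thurston's map}
for the pattern is
\[\sigma=R_{e_1,\ell_1}\circ\cdots\circ R_{e_k,\ell_k}\circ S\;.\]
By Lemma~\ref{lem:factor}, $\sigma(x)$ is the pull-back of the shifted
polygon by a chain whose critical values are where the pattern prescribes.

\paragraph{Main Theorem.}
\begin{em}
Let the exponents $\ell_1,\ldots,\ell_k>1$ and a pattern be given.
\begin{enumerate}
\item Suppose that the pattern has no obstruction. Then it is realized by
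a chain, which is unique up to equivalence. Its polygon is the only fixed
point of $\sigma$, and every orbit of $\sigma$ converges to it
exponentially fast. The eigenvalues of $D\sigma$ at this point lie in the
open unit disc, and the point depends real-analytically on the exponents.
\item Suppose that the pattern has an obstruction. Then no chain realizes
it, and every orbit of $\sigma$ eventually leaves every compact subset of
$\T_n$.
\end{enumerate}
\end{em}

\subparagraph{A comment.}
In particular, whether a pattern can be realized does not depend on the
exponents. The critical points of a chain come in pairs of equal order.
The next theorem removes this restriction by passing to a quotient of the
circle.

\paragraph{A family with independent critical points.}
Let $\phi_\ell$ be the increasing homeomorphism of $\R$ determined by
\[\phi_\ell(0)=0\;,\qquad\phi_\ell(\theta+1)=\phi_\ell(\theta)+1\;,\qquad
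\tan\frac{\pi\phi_\ell(\theta)}{2}
=P_\ell\Bigl(\tan\frac{\pi\theta}{2}\Bigr)\;.\]
On $\R/\Z$ it has a single critical point, at $0$, of order $\ell$. For
$\omega\in(\R/\Z)^k$ we put
\[f_\omega=\Phi_k\circ\cdots\circ\Phi_1\;,\qquad
\Phi_j(\theta)=\phi_{\ell_j}(\theta)+\omega_j\;.\]
The critical points of $f_\omega$ are
$c_j=(\Phi_{j-1}\circ\cdots\circ\Phi_1)^{-1}(0)$, with $c_1=0$.

Suppose that they are all periodic. Label the union of their orbits
$\theta_0=0,\theta_1,\ldots,\theta_{n-1}$ in cyclic order. Then
$f_\omega(\theta_i)=\theta_{i+r}$ and $c_j=\theta_{a_j}$ for some residues
$r$ and $a_1=0,a_2,\ldots,a_k$ in $\Z/n$. Moreover,
\begin{equation}\label{eq:adm}
\mbox{every element of $\Z/n$ has the form $a_j+sr$.}
\end{equation}
Any data $(n,r,a_1=0,a_2,\ldots,a_k)$ satisfying (\ref{eq:adm}) will be
called a {\bf critical pattern}.

For a critical pattern, one round of the algorithm goes as follows. We
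start from an increasing sequence $(\theta_i)_{i\in\Z}$ with
$\theta_{i+n}=\theta_i+1$, and represent $r$ and the $a_j$ by integers in
$[0,n)$. We set $\theta^k_i=\theta_{i+r}$ and, for $j=k,\ldots,1$,
\begin{equation}\label{eq:round}
\omega_j=\theta^j_{a_j}\;,\qquad
\theta^{j-1}_i=\phi_{\ell_j}^{-1}(\theta^j_i-\omega_j)\;.
\end{equation}
The round returns the parameter $\omega$ and the new sequence $\theta^0$,
which has $\theta^0_0=0$.

\paragraph{Uniqueness Theorem.}
\begin{em}
For all real $\ell_1,\ldots,\ell_k>1$, each critical pattern occurs for
exactly one $\omega\in(\R/\Z)^k$. From any initial sequence, the
parameters returned by successive rounds converge to it exponentially
fast.

If the $a_j$ are distinct, the critical relations are also transversal.
Namely, let $s_j\geq1$ be the least integer for which $a_j+s_jr$ is one of
the critical indices, say $a_{\pi(j)}$. Then
\[\omega\mapsto
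\bigl(f_\omega^{s_j}(c_j(\omega))-c_{\pi(j)}(\omega)\bigr)_{j=1,\ldots,k}\]
has an invertible derivative at that parameter.
\end{em}

\subsection{Plan of the proof}
Under iteration of $\sigma$ a cut is carried around the polygon by the
shift. Each time a chord crosses it, its size is divided by an exponent,
up to a bounded error. So in the absence of obstructions all orbits are
bounded, and the Contraction Lemma applies with a uniform constant. A cut
which is never crossed can only grow. The Uniqueness Theorem is the case
of polygons symmetric under a half-turn, for which no obstruction is
possible.

\section{Proof of the Main Theorem}
\subsection{Realizations and fixed points}
If a chain realizes the pattern on $x$, put
$x^j=F_j\circ\cdots\circ F_1(x)$. Then $x^k=Sx$, and
$x^{j-1}=R_{e_j,\ell_j}(x^j)$ in $\T_n$ by Lemma~\ref{lem:factor}. So $x$
is fixed by $\sigma$.

Conversely, let $x$ represent a fixed point. Set $x^0=x$ and $x^k=Sx$, and
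choose polygons $x^1,\ldots,x^{k-1}$ which satisfy the same relations.
Lemma~\ref{lem:factor} gives unique factors $F_j$ which carry $x^{j-1}$ to
$x^j$ and have the prescribed critical points. They form a realization.
Other choices of the representatives $x^0,\ldots,x^{k-1}$ replace it by an
equivalent chain. It is thus enough to study the fixed points of $\sigma$.

We will use the identity $L_\kappa(Sx)=L_{\kappa+r}(x)$.

\subsection{The two cases}
\paragraph{No obstruction.}
Put $\ell=\min_j\ell_j$ and $C=\sum_j\max(\log\ell_j,\log16)$. By
Lemma~\ref{lem:cuts},
\[L_\kappa(\sigma x)\leq\tau_\kappa L_{\kappa+r}(x)+C\;,\]
where $\tau_\kappa=1/\ell$ if some $e_j$ crosses $\kappa$, and
$\tau_\kappa=1$ otherwise. Every cut $\kappa$ has a crossed cut among
$\kappa,\kappa+r,\ldots,\kappa+(n-1)r$. Hence
\[L(\sigma x)\leq L(x)+C\;,\qquad L(\sigma^nx)\leq L(x)/\ell+nC\;.\]
By Lemma~\ref{lem:compact}, all the forward images of a given compact set
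lie in one compact set.

Let $\gamma$ be a smooth compact path in $\T_n$, and let $Z$ be a compact
set containing all the paths $\sigma^m\gamma$, $m\geq0$. The shift is an
isometry. By the Contraction Lemma and continuity there is $\lambda<1$
such that $\|D\sigma\|\leq\lambda$ on $Z$. So
\begin{equation}\label{eq:length}
{\rm length}(\sigma^m\gamma)\leq\lambda^m\,{\rm length}(\gamma)\;.
\end{equation}

We first apply (\ref{eq:length}) to a path from $x$ to $\sigma x$. The
orbit of $x$ is then a Cauchy sequence in $Z$, and converges exponentially
fast to a fixed point. Next we apply it to a path between two fixed
points, and conclude that they coincide.

At the fixed point $\|D\sigma\|<1$, which gives the claim about the
eigenvalues. The map $\sigma$ is real-analytic in the polygon and the
exponents jointly. So the analytic dependence follows from the implicit
function theorem.

\paragraph{An obstruction.}
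If $\kappa$ is an obstruction, let
\[\Lambda(x)=\sum_{s=0}^{n-1}L_{\kappa+sr}(x)\;.\]
This function is invariant under $S$. By the first part of
Lemma~\ref{lem:cuts} it increases strictly under each $R_{e_j,\ell_j}$.
So $\Lambda(\sigma x)>\Lambda(x)$ for all $x$. If an orbit had an
accumulation point $y$, the increasing values of $\Lambda$ along it would
converge both to $\Lambda(y)$ and to $\Lambda(\sigma y)$. This is
impossible. In particular there is no fixed point, and the Main Theorem is
proved.

\subsection{Proof of the Uniqueness Theorem}
If $n=1$, the pattern forces $\omega=0$ and the claims are immediate. Let
$n\geq2$. Denote by ${\cal S}$ the space of increasing sequences with
$\theta_0=0$ and $\theta_{i+n}=\theta_i+1$, and by
$\bar\sigma:{\cal S}\to{\cal S}$ the map $\theta\mapsto\theta^0$ given by
(\ref{eq:round}).

A fixed point of $\bar\sigma$ returns a parameter with the given critical
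pattern. Conversely, let $\omega$ have that pattern. A round applied to
the union of its critical orbits returns the same sequence and the same
$\omega$. So we must show that $\bar\sigma$ has a unique fixed point,
which attracts everything.

\paragraph{Passing to the double cover.}
Define $E:{\cal S}\to\T_{2n}$ by
\[E(\theta)_i=\tan\frac{\pi\theta_i}{2}\;,\qquad i\in\Z/2n\;.\]
In the coordinate $\tan(\pi\theta/2)$, translations of $\theta$ become the
rotations in $G$, translation by $1$ becomes $\iota$, and $\phi_\ell$
becomes $P_\ell$. Therefore $E\circ\bar\sigma=\sigma\circ E$, where
$\sigma$ is Thurston's map for the pattern with $2n$ points, shift $r$,
and chords $e_j=\{a_j,a_j+n\}$.

\begin{lem}\label{lem:embed}
$E$ is a smooth embedding onto a closed subset of $\T_{2n}$.
\end{lem}
\begin{proof}
The image lies in the closed set of classes fixed by the shift
$i\mapsto i+n$. Let $x$ represent such a class, so that
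$J(x_i)=x_{i+n}$ for some $J\in G$. Then $J$ is an involution, hence is
conjugate to $\iota$ in $G$. The centralizer of $\iota$ is the group of
rotations. So the class has exactly one representative with $J=\iota$ and
$x_0=0$. This representative has the form $E(\theta)$ for a unique
$\theta$, and it depends smoothly on the class, since $J$ does.
\end{proof}

\paragraph{There is no obstruction.}
Any cut of $\Z/2n$ has a block with at most $n$ elements. By
(\ref{eq:adm}), after a shift by a suitable multiple of $r$ this block
contains one of $a_j$, $a_j+n$ for some $j$. It cannot contain both, since
it consists of at most $n$ consecutive indices. So $e_j$ crosses the
shifted cut.

By the Main Theorem, all orbits of $\sigma$ converge exponentially fast to
one point. By Lemma~\ref{lem:embed} this point is in $E({\cal S})$, and
the orbits of $\bar\sigma$ converge exponentially fast to its preimage.
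The eigenvalues of $D\bar\sigma$ there are among those of $D\sigma$. The
parameter returned by a round is a smooth function of the input. This
proves the first part of the theorem.

\paragraph{Transversality.}
Let the $a_j$ be distinct. Each index is then uniquely of the form
$i=a_j+sr$ with $0\leq s<s_j$. For $\omega$ near the parameter just found,
put
\[\theta_i(\omega)=f_\omega^s(c_j(\omega))\;,\qquad
y_{i+r}(\omega)=f_\omega(\theta_i(\omega))\;.\]
These points depend smoothly on $\omega$. Indeed, in computing them a map
$\Phi_j$ is either applied exactly at $0$, or it or its inverse is used
away from the singularity.

We have $y_i=\theta_i$ except at the indices $a_{\pi(j)}$, where the
difference is the $j$-th critical relation. A round applied to $y(\omega)$
returns $\theta(\omega)$ and $\omega$.

Suppose that the derivatives of all the relations vanish on a vector
$\dot\omega$. Then $\dot y=\dot\theta$, so
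$\dot\theta=D\bar\sigma\,\dot\theta$. As $1$ is not an eigenvalue,
$\dot y=\dot\theta=0$. Since $\omega$ is a smooth function of $y$, we get
$\dot\omega=0$. This ends the proof.

\subsection{Final remarks}
\paragraph{Turning points.}
The pull-back by $|x|^{\ell}$ consists of a root, followed by the
reflection of some of the marked points to the other side of the critical
point. The Contraction Lemma controls the first operation. It says nothing
about the second, which changes the cyclic order. For this reason the
unimodal question of \cite{list} is not answered here.

\paragraph{Irrational rotation numbers.}
We have treated finite critical orbits only. It is natural to expect that
$f_\omega$ is also determined by the order of its critical orbits when the
rotation number is irrational. The constant $\lambda$ in
(\ref{eq:length}) depends on the pattern, so this does not follow from
our theorems by a passage to the limit.

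\end{document}
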